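\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{bigtheorem}{Theorem}
\renewcommand{\thebigtheorem}{\Alph{bigtheorem}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}

\renewcommand{\O}{\mathcal{O}}
\renewcommand{\H}{\mathrm{H}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Aff}{\mathbb{A}}
\newcommand{\Ad}{\mathbf{A}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\tv}[3]{[\overrightarrow{#2#3}]_{#1}}
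\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\fil}{fil}
\DeclareMathOperator{\sw}{sw}
\DeclareMathOperator{\inv}{inv}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\dlog}{dlog}

\title{Equidistribution for the wild Brauer group}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 14F22; Secondary 14G12, 14G20, 11L07}

\begin{document}

\begin{abstract}
We prove that the exponential sum attached to a Brauer class on a $p$-adic variety decays exponentially with the Swan conductor of the class. For a variety with good reduction and torsion-free geometric Picard group, it follows that the local points equidistribute among the characters of the Brauer group once the residue field is large, however ramified the ground field may be. Swinnerton-Dyer asked whether places of good reduction can be ignored in the Brauer--Manin obstruction. For weak approximation they cannot. We show that for the Hasse principle they can, apart from places whose norm is below a bound that depends only on the geometry of the variety and not on the number field. Examples show that these exceptions are necessary.
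\end{abstract}

\maketitle

\section{Introduction}

Let $k$ be a finite extension of $\Q_p$. Write $\O_k$ for its valuation ring, $\pi$ for a uniformiser, $e$ for the absolute ramification index and $\F$ for the residue field, of cardinality $q=p^f$. Let $\X$ be a smooth proper $\O_k$-scheme with geometrically connected generic fibre $X$ and special fibre $Y$. Each point of $X(k)$ defines a character of $\Br X$, and the contribution of $k$ to a Brauer--Manin obstruction is determined by the set of characters so obtained. On classes of order prime to $p$ this set is governed by torsors over $Y$, and it can be found from the Lang--Weil estimates \cite[\S5]{Bright}. In this article we determine it on the whole Brauer group. The difficulty lies with the classes of $p$-power order, whose values may depend on arbitrarily many $\pi$-adic digits of a point.

Let $\E(X)$ be the set of homomorphisms $\Br X\to\Q/\Z$ which vanish on $\Br\X$ and agree with the invariant map on constant classes. Every zero-cycle of degree one gives an element of $\E(X)$. In particular there is a continuous map
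\[
\ev\colon X(k)\to\E(X),\qquad \ev(P)(\A)=\inv\A(P).
\]
The set $\E(X)$ is a torsor under the compact group dual to $\Br X/(\Br\X+\Br k)$, so it has an invariant probability measure. We give $X(k)=\X(\O_k)$ the probability measure that is uniform modulo every power of $\pi$. For $s\ge1$, the \emph{ball} $B(P,s)$ \emph{of level} $s$ consists of the points congruent to $P$ modulo $\pi^s$. We write $\fil_n\Br X$ for the group of classes whose Swan conductor along $Y$, in the sense of Kato \cite{Kato}, is at most $n$.

Our constants will be uniform in families. By an \emph{admissible family} we mean a smooth proper morphism $\V\to T$ of schemes of finite type over $\Z$, with geometrically connected fibres of some dimension $m\ge1$, whose geometric fibres in characteristic zero have torsion-free Picard group. A \emph{member} of the family over a ring $R$ is its pullback along a point of $T(R)$.

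\begin{bigtheorem}\label{thm:A}
For every admissible family there is a positive integer $C$ such that the following statements hold for every prime $p$, every finite extension $k/\Q_p$ and every member $\X$ over $\O_k$.
\begin{enumerate}
\item\label{A1} If $q\ge C$, then $\ev\colon X(k)\to\E(X)$ is surjective. The image measure has a density which differs from $1$ by at most $C/q$ everywhere.
\item\label{A2} If $1\le s\le p/C$, then $\ev$ maps every ball of level $s$ onto $\E(X)$. The image of the probability measure on the ball has a density which differs from $1$ by at most $q^{-p/C}$ everywhere.
\item\label{A3} If $e\ge C$, then the image of $\ev$ is stable under translation by all characters of $\Br X/\fil_C\Br X$.
\end{enumerate}
\end{bigtheorem}

\begin{remark}\label{rem:A}
\begin{enumerate}
\item By part~(\ref{A1}), when $q\ge C$ every zero-cycle of degree one on $X$ is Brauer equivalent to a single rational point. No restriction is placed on $e$, or on the orders and conductors of the classes.
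\item A smooth proper variety over a number field with torsion-free geometric Picard group spreads out to an admissible family. The resulting constant serves for all finite extensions of that field.
\item One constant also serves for all smooth subvarieties of $\P^N$ with a given Hilbert polynomial and torsion-free geometric Picard group. Over $\mathbb C$ the last condition says that $\H_1(X(\mathbb C),\Z)=0$. It is therefore open and closed on the scheme parametrising smooth connected subvarieties in characteristic zero, and we take for $T$ the closure of this locus in the Hilbert scheme over $\Z$.
\item Some hypothesis on the Picard group is needed. On a curve of genus at least two, the Brauer group separates divisor classes by Lichtenbaum's duality, and most classes of degree one do not contain a point.
\end{enumerate}
\end{remark}

We deduce Theorem~\ref{thm:A} from an estimate for a single class, which requires neither properness nor any hypothesis on the Picard group. Fix an injective character $\psi\colon\Q/\Z\to\mathbb C^\times$. For a non-empty finite union of balls $D$, let $M(\A,D)$ be the absolute value of the mean of $\psi(\inv\A(P))$ over $P\in D$. A class $\A$ of conductor $n\ge1$ has a refined Swan conductor, given by a $2$-form $\alpha$ and a $1$-form $\beta$ on $Y$, not both zero. For $y\in Y(\F)$ put
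\begin{equation}\label{eq:delta}
\delta_y(\A)=\min(\ord_y\alpha+2,\ \ord_y\beta+1),
\end{equation}
where $\ord_y$ is the order of vanishing at $y$.

\begin{bigtheorem}\label{thm:B}
Let $\X$ be a smooth separated $\O_k$-scheme of finite type with geometrically irreducible fibres $X$ and $Y$. Let $\A\in\Br X$ have Swan conductor $n\ge1$. Let $P\in\X(\O_k)$ reduce to $y$, and let $\delta\ge\delta_y(\A)$ be an integer. Then, for every $s\ge1$,
\[
M(\A,B(P,s))\le q^{\,3\delta+\frac{s+1}{4}-\frac{n}{4\delta}}.
\]
\end{bigtheorem}

The point of Theorem~\ref{thm:B} is that the saving is exponential in $n$, at a rate that does not depend on $k$. This is enough to outweigh the number of classes of conductor $n$.

Our starting point is the work of Bright and Newton \cite{BN}, who expressed the variation of a class on balls of level close to its conductor in terms of $\alpha$ and $\beta$. They showed that a single class takes all possible values under hypotheses on the size of its conductor and on the non-vanishing of these forms \cite[Theorem~8.1(5)]{BN}. Ambrosi, Newton and Pagano proved surjectivity, over a large enough residue field, for a single class of order $p$ that stays wild over all finite extensions \cite[Proposition~2.2.3]{ANP}. Ieronymou \cite{Ieronymou} and Pagano \cite{Pagano} give conditions under which all evaluation maps are constant. An obstruction to the Hasse principle can come from several classes together, so what is needed is joint surjectivity. For tame classes this was studied by Bright \cite{Bright,BrightFam}, and Theorem~\ref{thm:A} is the wild counterpart of his results. The proof of Theorem~\ref{thm:B} is modelled on the $p$-adic method of stationary phase (see \cite{Igusa}), with the refined Swan conductor in place of the derivative of a phase function.

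\subsection*{Applications to the Brauer--Manin obstruction}
Let $V$ be a smooth, proper, geometrically connected variety over a number field $L$. For a subgroup $G\subset\Br V$, write $V(\Ad_L)^G$ for the set of adelic points $(P_v)$ with $\sum_v\inv_v\A(P_v)=0$ for all $\A\in G$. This set contains $V(L)$. The following is \cite[Question~1]{CTS}.

\begin{question}[Swinnerton-Dyer]\label{q:SD}
Suppose that $\Pic\bar V$ is torsion-free. Let $S$ be a finite set of places containing the Archimedean places and the places of bad reduction. Is $V(\Ad_L)^{\Br}$ of the form $Z\times\prod_{v\notin S}V(L_v)$, with $Z$ open and closed in $\prod_{v\in S}V(L_v)$?
\end{question}

Bright and Newton showed that the answer is no. A product decomposition does hold once $S$ is enlarged \cite[Theorem~D]{BN}, but the enlargement depends on the ramification of $L$. This dependence cannot be avoided: if $V$ has a non-zero global $2$-form, then almost every prime carries a non-constant evaluation map over some finite extension of $L$. See \cite[Theorem~C]{BN} for ordinary primes and \cite{ANP} in general.

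Our next result shows that a set $S$ chosen uniformly in $L$ is nevertheless enough to decide whether the Brauer--Manin set is empty. For a finite place $v$, let $\p_v$, $p_v$, $q_v$ and $e_v$ denote the prime ideal, the residue characteristic, the norm and the absolute ramification index.

\begin{bigtheorem}\label{thm:C}
Fix an admissible family, and let $C$ be as in Theorem~\ref{thm:A}. Let $L$ be any number field and $S$ a finite set of places containing the Archimedean ones, such that every $v\notin S$ satisfies $q_v\ge C$ or $e_v\ge C$. Let $V$ be the generic fibre of a member over $\O_{L,S}$. Let $G\subset\Br V$ consist of the classes whose Swan conductor at each $v\notin S$ is zero if $q_v\ge C$, and at most $C$ otherwise.
\begin{enumerate}
\item\label{C1} For every $(P_v)\in V(\Ad_L)^G$ there is $(Q_v)\in V(\Ad_L)^{\Br}$ such that $Q_v=P_v$ for $v\in S$, and $Q_v\equiv P_v$ modulo $\p_v^{\lfloor p_v/C\rfloor}$ for $v\notin S$.
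\item\label{C2} Suppose that $q_v\ge C$ for all $v\notin S$. Then
\[
V(\Ad_L)^G=Z\times\prod_{v\notin S}V(L_v),
\]
where $Z$ is the projection of $V(\Ad_L)^{\Br}$ to $\prod_{v\in S}V(L_v)$.
\end{enumerate}
\end{bigtheorem}

Thus, in the situation of~(\ref{C2}), Swinnerton-Dyer's product formula becomes true after reducing each coordinate outside $S$ modulo $\p_v^{\lfloor p_v/C\rfloor}$. Wild classes at those places never obstruct the Hasse principle, and they never obstruct approximation at $S$.

\begin{corollary}\label{cor:cycles}
Let $L$ be a totally imaginary number field with no prime of norm less than $C$, and let $V$ be the generic fibre of a member over $\O_L$. Then $V(\Ad_L)^{\Br}$ is non-empty if and only if there is a family of local zero-cycles of degree one orthogonal to $\Br V$.
\end{corollary}

One might hope to remove the hypothesis on the norms, or at least to make $C$ an absolute constant. Neither is possible.

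\begin{bigtheorem}\label{thm:D}
Let $p$ be a prime and $q_0$ an integer. There are a number field $L$ and a smooth, projective, geometrically simply connected threefold $V$ over $L$ with the following properties.
\begin{enumerate}
\item Every place above $p$ has norm at least $q_0$ and is a place of good reduction for $V$.
\item The set $V(\Ad_L)^{\Br}$ is empty.
\item Some adelic point of $V$ is orthogonal to all classes having Swan conductor zero at the places above $p$.
\end{enumerate}
\end{bigtheorem}

\begin{remark}
These results have definite limits. They describe the Brauer--Manin set, and do not address the harder problem of when that set contains a rational point. They say nothing about evaluation at places of bad reduction. We do not prove that the closed set $Z$ is open, and we do not compute $C$.
\end{remark}

\subsection*{Outline of the paper}
Section~\ref{sec:Kato} states the results of Kato and of Bright and Newton that we use, and bounds the number of classes of given conductor. Section~\ref{sec:tame} deals with tame classes and collects the constants attached to a family. In Section~\ref{sec:blowup} we show that the Swan conductor is convex along a sequence of point blowups. Section~\ref{sec:affine} contains two elementary estimates. Theorem~\ref{thm:B} is proved in Section~\ref{sec:B} and Theorem~\ref{thm:A} in Section~\ref{sec:A}. The global statements are proved in Section~\ref{sec:global}.

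\subsection*{Notation}
For an Abelian group $A$ we write $A[n]$ for the $n$-torsion and $A^\vee$ for $\Hom(A,\Q/\Z)$. We often write $\Br k$ for its image in $\Br X$. A bar denotes base change to an algebraic closure. A \emph{smooth model} of a smooth geometrically irreducible $k$-variety $X$ of dimension $m$ is a smooth separated $\O_k$-scheme of finite type with generic fibre $X$ and geometrically irreducible special fibre. A \emph{residue disc} of a smooth model is a ball of level $1$.

\section{Kato's refined Swan conductor}\label{sec:Kato}

Let $\X$ be a smooth model of $X$, with special fibre $Y$. Let $K$ be the fraction field of the Henselisation of $\O_{\X,Y}$. By definition \cite[\S2]{Kato}, a class $\chi\in\Br K$ lies in $\fil_n$ if the symbol $\{\chi,1+\pi^{n+1}\tau\}$ vanishes in Kato's group $V^3(\O_K[\tau])$, where $\tau$ is a variable. All we need to know about this symbol is that it is bilinear and functorial for $\O_K$-algebra maps; see \cite[\S2.1]{BN}. The filtration is increasing and exhaustive, and we pull it back to $\Br X$. The Swan conductor $\sw(\A)$ is the least $n\ge0$ with $\A\in\fil_n\Br X$. If $n=\sw(\A)\ge1$, the refined Swan conductor of $\A$ has the form
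\[
\pi^{-n}(\alpha+\beta\wedge\dlog\pi),
\]
and we call $(\alpha,\beta)$ the \emph{forms of $\A$}. All of these notions depend on the model.

\begin{proposition}[{\cite[Propositions~2.6 and~3.1, Corollary~3.7, Lemma~2.17, Theorem~4.1, Lemma~11.2]{BN}}]\label{prop:facts}\leavevmode
\begin{enumerate}
\item\label{f1} The group $\fil_0\Br X$ contains the constant classes and the classes of order prime to $p$. Its elements have constant evaluation on each residue disc.
\item\label{f2} There is a residue map $\fil_0\Br X\to\H^1(Y,\Q/\Z)$ with kernel $\Br\X$. It maps $\Br k$ onto $\H^1(\F,\Q/\Z)$.
\item\label{f3} If $\sw(\A)=n\ge1$, then the forms of $\A$ are regular on $Y$, are not both zero, and satisfy $d\beta=n\alpha$. In particular, $\beta=0$ implies $p\mid n$.
\item\label{f4} If $\H^0(Y,\Omega^1)=0$ and $e<p-1$, then $\fil_0\Br X=\Br X$.
\end{enumerate}
\end{proposition}

The balls of level $i+1$ in $B(P,i)$ are in bijection with the tangent space of $Y$ at the reduction of $P$. We write $\tv{i}{P}{Q}$ for the vector corresponding to $Q\in B(P,i)$, and $\Tr$ for the trace from $\F$ to $\F_p$.

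\begin{theorem}[Bright--Newton, {\cite[Theorem~8.1 and Lemma~8.10]{BN}}]\label{thm:BN}
Let $\A$ have conductor $n\ge1$ and forms $(\alpha,\beta)$. Let $P\in\X(\O_k)$ reduce to $y$.
\begin{enumerate}
\item\label{BN1} For $Q\in B(P,n)$ we have $\inv\A(Q)-\inv\A(P)=\frac1p\Tr\beta_y(\tv{n}{P}{Q})$.
\item\label{BN2} If $\beta=0$ and $n>2$, there is a linear form $\gamma$ on $T_yY$ such that, for $Q\in B(P,1)$ and $R\in B(Q,n-1)$,
\[
\inv\A(R)-\inv\A(Q)=\tfrac1p\Tr\bigl(\gamma(\tv{n-1}{Q}{R})-\alpha_y(\tv{1}{P}{Q},\tv{n-1}{Q}{R})\bigr).
\]
\item\label{BN3} If $\beta=0$ and $n=p=2$, there is a quadratic polynomial $h$ on $T_yY$, with $h(v+w)-h(v)-h(w)=\alpha_y(v,w)$, such that $\inv\A(Q)-\inv\A(P)=\frac12\Tr h(\tv{1}{P}{Q})$ for $Q\in B(P,1)$.
\end{enumerate}
\end{theorem}

We shall use the following case of Kato's integrality theorem.

\begin{theorem}[Kato, {\cite[Theorem~7.1]{Kato}}]\label{thm:Kato}
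Let $A$ be an excellent regular local ring of dimension two, with regular parameters $\pi_1,\pi_2$ and finitely generated residue field of characteristic $p$. Let $\chi\in\Br A[1/\pi_1\pi_2]$ have conductor $n_i\ge0$ along $\pi_i=0$, and suppose that $n_1\ge1$. Write the refined Swan conductor along $\pi_1=0$ as
\[
\pi_1^{-n_1}\pi_2^{-n_2}(a+b\wedge\dlog\pi_1).
\]
Then the forms $a$ and $b$ on $\Spec(A/\pi_1)$ have at most logarithmic poles along $\pi_2=0$.
\end{theorem}

The next lemma bounds the size of the filtration. Its first step is the computation of \cite[Lemma~2.19(1)]{BN}, extended to small conductors.

\begin{lemma}\label{lem:count}
Suppose that $(\Br X/\Br k)[p]$ has dimension at most $r$ over $\F_p$. Then, for every smooth model of $X$ and every $n\ge1$, the quotient $\fil_n\Br X/\fil_0\Br X$ is a $p$-group of order at most $(pn)^r\,p^{rn/e}$.
\end{lemma}

\begin{proof}
Put $j=\max(n-e,\lfloor n/p\rfloor)$. Then $e+j+1\ge n+1$ and $p(j+1)\ge n+1$, so $(1+\pi^{j+1}\tau)^p=1+\pi^{n+1}\tau'$ with $\tau'\in\O_K[\tau]$. For $\chi\in\fil_n$ we obtain
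\[
\{p\chi,1+\pi^{j+1}\tau\}=\{\chi,1+\pi^{n+1}\tau'\}=0,
\]
by functoriality for $\tau\mapsto\tau'$. Hence $p\fil_n\subset\fil_j$. Repeat this until the index is zero. At most $n/e$ of the steps subtract $e$, and at most $1+\log_pn$ of them divide by $p$. The quotient in the statement is therefore killed by $p^a$ for some $a\le n/e+1+\log_pn$.

The dual of the $p$-primary part of $\Br X/\Br k$ is a $\Z_p$-module generated by $r$ elements, and so are all its subquotients. Our quotient thus has order at most $p^{ar}$.
\end{proof}

\section{The tame part, and bounds in families}\label{sec:tame}

In this section we fix an admissible family $\V\to T$.

\begin{lemma}\label{lem:tame}
If $\X$ is a member over $\O_k$, then $\fil_0\Br X=\Br\X+\Br k$.
\end{lemma}

\begin{proof}
The Kummer sequence gives $\H^1(\bar X,\Z/n)=0$ for all $n$. By \cite[Lemma~11.4]{BN} the same holds for $\bar Y$. Hence $\H^1(Y,\Q/\Z)=\H^1(\F,\Q/\Z)$, and Proposition~\ref{prop:facts}(\ref{f2}) applies.
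\end{proof}

In particular, $\E(X)$ is a torsor under $(\Br X/\fil_0\Br X)^\vee$.

\begin{lemma}\label{lem:family}
There are positive integers $r$, $\Delta$ and $c$, depending only on the family, such that every member $\X$ over any $\O_k$ has the following properties.
\begin{enumerate}
\item\label{u1} The dimension of $(\Br X/\Br k)[p]$ is at most $r$.
\item\label{u2} A non-zero regular $1$-form or $2$-form on $Y$ vanishes to order at most $\Delta-2$ at each point of $Y(\F)$, and vanishes at no more than $cq^{m-1}$ of these points.
\item\label{u3} If $q\ge c$, then $\#Y(\F)\ge q^m/2$.
\item\label{u4} If $p\ge c$, then $\H^0(Y,\Omega^1)=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
(\ref{u1}) The kernel of $\Br X/\Br k\to\Br\bar X$ embeds in $\H^1(k,\Pic\bar X)$. As $\Pic\bar X$ is torsion-free, the $p$-torsion of this group is a subquotient of $(\Pic\bar X)/p$. The dimension in question is therefore at most
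\[
\dim(\Pic\bar X)/p+\dim(\Br\bar X)[p]=\dim\H^2(\bar X,\mu_p).
\]
The complex fibres of the family have finitely many homotopy types, so this is bounded independently of $\X$ and $p$.

(\ref{u2}) Let $j\in\{1,2\}$. The statement concerns fibres over fields, so we may stratify $T$. We may then assume that the direct image of $\Omega^j_{\V/T}$ is locally free and commutes with base change. Let $T'\to T$ be the bundle of lines in this direct image. On $\V\times_TT'$ there is a tautological relative $j$-form, defined up to scaling, which is non-zero on every fibre over $T'$. Let $W_t$ be the closed subset where it vanishes along the fibre to order at least $t$. The $W_t$ form a decreasing sequence. Their intersection is empty because the fibres are geometrically integral. Hence some $W_t$ is empty, which gives $\Delta$. The morphism $W_1\to T'$ is of finite type with fibres of dimension less than $m$, so the Lang--Weil estimates \cite{LW} bound the number of zeros.

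(\ref{u3}) This also follows from \cite{LW}.

(\ref{u4}) The locus in $T$ where the fibre has a non-zero regular $1$-form is closed. By Hodge theory it has no point of characteristic zero, so it lies over finitely many primes.
\end{proof}

\section{Blowing up}\label{sec:blowup}

Let $\X$ be a smooth model of $X$ and let $y\in Y(\F)$. Choose regular parameters $\pi,x_1,\dots,x_m$ at $y$. Blow up $\X$ at $y$, and let $E\cong\P^m_\F$ be the exceptional divisor, $\widetilde Y$ the strict transform of $Y$, and $H=E\cap\widetilde Y$. Removing $\widetilde Y$ leaves another smooth model $\X'$ of $X$. Its special fibre is $E\setminus H\cong\Aff^m_\F$, with coordinates $u_i=x_i/\pi$. The set $\X'(\O_k)$ is the residue disc of $y$, and the balls of level $s$ for $\X'$ are the balls of level $s+1$ for $\X$ in this disc.

The following lemma relates the drop in the conductor to the forms on both models. For drops of $1$ and $2$, comparisons of this kind are made in \cite[Lemmas~8.3 and~8.4]{BN}.

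\begin{lemma}\label{lem:blowup}
Let $\A\in\Br X$ have conductor $n\ge0$ on $\X$ and conductor $n'\ge0$ on $\X'$. Put $d=n-n'$.
\begin{enumerate}
\item\label{b1} If $n\ge1$, then $d\le\delta_y(\A)$.
\item\label{b2} If $n'\ge1$, let $(\alpha',\beta')$ be the forms of $\A$ on $\X'$. Then the coefficients of $\alpha'$ are polynomials of degree at most $d-2$ in the $u_i$, and those of $\beta'$ have degree at most $d-1$. In particular, $d\ge1$.
\end{enumerate}
\end{lemma}

\begin{proof}
At the generic point of $H$, the divisors $E$ and $\widetilde Y$ are cut out by $\pi_E=x_1$ and $\pi_Y=1/u_1$, and $\pi=\pi_Y\pi_E$. We apply Theorem~\ref{thm:Kato} to the local ring at this point, once for each divisor.

(\ref{b1}) The refined Swan conductor along $\widetilde Y$ is
\[
\pi_Y^{-n}\pi_E^{-n'}\cdot\pi_E^{-d}\bigl(\alpha+\beta\wedge\dlog\pi_E+\beta\wedge\dlog\pi_Y\bigr).
\]
So $\pi_E^{-d}\beta$ and $\pi_E^{-d}(\alpha+\beta\wedge\dlog\pi_E)$ have at most logarithmic poles along $H$. The same is then true of $\pi_E^{-d}\alpha$. The forms
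\[
dx_i/x_1=d(x_i/x_1)+(x_i/x_1)\dlog x_1\qquad(1\le i\le m)
\]
are a basis of $\Omega^1_{\widetilde Y}(\log H)$ at the generic point of $H$. The valuation along $H$ of a function on $Y$ is its order at $y$. Hence, for a regular $j$-form $\omega$ on $Y$, the form $\pi_E^{-d}\omega$ has at most a logarithmic pole exactly when $d\le\ord_y\omega+j$. This proves~(\ref{b1}).

(\ref{b2}) The refined Swan conductor along $E$ is
\[
\pi_Y^{-n}\pi_E^{-n'}\cdot\pi_Y^{d}\bigl(\alpha'+\beta'\wedge\dlog\pi_Y+\beta'\wedge\dlog\pi_E\bigr).
\]
As before, $\pi_Y^d\alpha'$ and $\pi_Y^d\beta'$ have at most logarithmic poles along $H$. The coefficients of $\alpha'$ and $\beta'$ are polynomials by Proposition~\ref{prop:facts}(\ref{f3}). The forms $du_i/u_1$ are a basis of $\Omega^1_E(\log H)$ at the generic point of $H$, and a polynomial has a pole along $H$ of order equal to its degree. Hence, for a polynomial $j$-form $\omega$, the form $\pi_Y^d\omega$ has at most a logarithmic pole exactly when the coefficients of $\omega$ have degree at most $d-j$. Finally $d\ge1$, because $\alpha'$ and $\beta'$ are not both zero.
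\end{proof}

We need one more precise fact about a drop of $2$.

\begin{lemma}[Bright--Newton]\label{lem:two}
Suppose that $n>2$, $\beta=0$ and $\alpha_y\ne0$. Then $n'=n-2$ and $\beta'\ne0$.
\end{lemma}

\begin{proof}
We have $p\mid n$. Write $\alpha_y=\sum_{i>j}a_{ij}\,dx_i\wedge dx_j$. The case $s=0$ of \cite[Lemma~8.4]{BN} says that $n'=n-2$, and that $\beta'$ differs from $\sum_{i>j}a_{ij}(u_j\,du_i-u_i\,du_j)$ by a form with constant coefficients.
\end{proof}

Now let $D=B(P,i)$ be any ball. Repeating the construction $i$ times along $P$ gives a smooth model $\X_D$ of $X$, with $\X_D(\O_k)=D$ and with special fibre $\Aff^m_\F$. The $q^m$ balls of level $i+1$ in $D$ correspond to the points of $\Aff^m(\F)$; we call them the \emph{children} of $D$.

For a fixed class $\A$, let $n(D)$ be its conductor on $\X_D$. If $n(D)\ge1$, let $(\alpha_D,\beta_D)$ be its forms. Define the \emph{drop}
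\[
d(D)=n(B(P,i-1))-n(D),
\]
where $n(B(P,0))$ means $\sw(\A)$.

\begin{corollary}\label{cor:convex}
Let $D'$ be the child of $D$ corresponding to $z\in\Aff^m(\F)$. If $n(D)=0$, then $n(D')=0$. If $n(D)\ge1$, then
\[
1\le d(D')\le\min(\ord_z\alpha_D+2,\ \ord_z\beta_D+1)\le d(D).
\]
\end{corollary}

\begin{proof}
Apply Lemma~\ref{lem:blowup}, and note that a non-zero polynomial cannot vanish to an order greater than its degree.
\end{proof}

Thus the conductor of a class is a convex function of the level along any point. It decreases strictly until it reaches zero.

\section{Some calculations on $\Aff^m$}\label{sec:affine}

The first lemma will show that the drop can rarely stay the same at a zero of $\beta_D$.

\begin{lemma}\label{lem:poly}
Let $t\ge1$ and let $h\in\F[u_1,\dots,u_m]$ be non-zero of degree at most $t$. Then $h$ vanishes to order at least $t$ at no more than $q^{m-1}$ points of $\F^m$.
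\end{lemma}

\begin{proof}
We may assume that the origin is such a point, so that $h$ is homogeneous of degree $t$. If $a$ is any such point, then $h(u+a)$ is also homogeneous of degree $t$. It has the same leading part as $h$, so $h(u+a)=h(u)$. By homogeneity, $h(u+\lambda a)=h(u)$ for all $\lambda\in\bar\F$. Since $h$ is not constant, these points $a$ cannot span $\F^m$.
\end{proof}

The second lemma will be used for classes whose conductor is too small for Theorem~\ref{thm:B} to help.

\begin{lemma}\label{lem:small}
Let $\X$ be a smooth model, let $\A$ have conductor $n\ge1$ and forms $(\alpha,\beta)$, and let $D$ be the residue disc of $y\in Y(\F)$.
\begin{enumerate}
\item\label{s1} If $\beta_y\ne0$, then $M(\A,D)=0$.
\item\label{s2} If $\beta=0$ and $\alpha_y\ne0$, then $M(\A,D)\le1/q$.
\end{enumerate}
\end{lemma}

\begin{proof}
In case~(\ref{s1}), Theorem~\ref{thm:BN}(\ref{BN1}) shows that the mean is zero on every ball of level $n$ in $D$.

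In case~(\ref{s2}), fix $P\in D$. The radical of the alternating form $\alpha_y$ has codimension at least $2$. Suppose that $n>2$. By Theorem~\ref{thm:BN}(\ref{BN2}), the mean on $B(Q,n-1)$ is zero unless $\alpha_y(\tv{1}{P}{Q},\cdot)=\gamma$. This equation holds for a proportion at most $q^{-2}$ of the points $Q\in D$. If $n\le2$, then $n=p=2$ because $p\mid n$. With $h$ as in Theorem~\ref{thm:BN}(\ref{BN3}) we find
\[
M(\A,D)^2=q^{-2m}\sum_{w}(-1)^{\Tr h(w)}\sum_v(-1)^{\Tr\alpha_y(v,w)}\le q^{-2}.\qedhere
\]
\end{proof}

\section{Proof of Theorem~\ref{thm:B}}\label{sec:B}

Put $I=\lceil n/\delta\rceil$. If $s>I$, the asserted bound exceeds $1$, so we assume that $s\le I$.

Consider balls $D\subset B(P,1)$ of level $i$, with $1\le i\le I$. By Lemma~\ref{lem:blowup}, Corollary~\ref{cor:convex} and induction on $i$, they satisfy
\begin{equation}\label{eq:range}
1\le d(D)\le\delta,\qquad n(D)\ge n-i\delta.
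\end{equation}
In particular $n(D)\ge1$ whenever $i<I$. Call $D$ \emph{exceptional} if $i<I$, $d(D)=2$ and $\beta_D=0$. Put $\varepsilon(D)=1$ if $D$ is exceptional, and $\varepsilon(D)=0$ otherwise. We shall prove that
\begin{equation}\label{eq:induct}
M(\A,D)\le q^{\,3d(D)-(I-i-\varepsilon(D))/4}.
\end{equation}
The theorem follows on taking $D=B(P,s)$.

We use descending induction on $i$. For $i=I$ the right-hand side is at least $1$. Let $i<I$ and write $d=d(D)$. The number $M(\A,D)$ is at most the average of $M(\A,D')$ over the children $D'$ of $D$. Each child has $d(D')\le d$.

\emph{Suppose that $D$ is exceptional.} We claim that none of its children is exceptional. This is clear if $i+1=I$. If $i+1<I$, then \eqref{eq:range} gives $n(D)\ge\delta+1\ge3$. By Lemma~\ref{lem:blowup}(\ref{b2}), the non-zero form $\alpha_D$ has constant coefficients. Lemma~\ref{lem:two}, applied to $\X_D$, now shows that $\beta_{D'}\ne0$ for every child $D'$. This proves the claim. By induction each child satisfies $M(\A,D')\le q^{3d-(I-i-1)/4}$, which gives \eqref{eq:induct}.

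\emph{Suppose that $D$ is not exceptional.} If $\beta_D$ does not vanish at $z\in\Aff^m(\F)$, the corresponding child contributes zero, by Lemma~\ref{lem:small}(\ref{s1}) applied to $\X_D$. Let $\Sigma$ be the set of points $z$ at which $\beta_D$ vanishes and whose child has drop exactly $d$. We claim that $\#\Sigma\le q^{m-1}$. By Corollary~\ref{cor:convex}, every $z\in\Sigma$ satisfies
\[
\ord_z\beta_D\ge d-1,\qquad \ord_z\alpha_D\ge d-2.
\]
Compare this with the degree bounds of Lemma~\ref{lem:blowup}(\ref{b2}).
\begin{itemize}
\item If $\beta_D\ne0$ and $d=1$, then $\beta_D$ has constant coefficients, so $\Sigma$ is empty.
\item If $\beta_D\ne0$ and $d\ge2$, apply Lemma~\ref{lem:poly} with $t=d-1$ to a non-zero coefficient of $\beta_D$.
\item If $\beta_D=0$, then $\alpha_D\ne0$, so $d\ge2$. Since $D$ is not exceptional, $d\ge3$. Apply Lemma~\ref{lem:poly} with $t=d-2$ to a non-zero coefficient of $\alpha_D$.
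\end{itemize}
This proves the claim.

By induction, every child satisfies $M(\A,D')\le q^{3d(D')-(I-i-2)/4}$. The children indexed by $\Sigma$ form a proportion at most $1/q$ of all children. Every other child contributes zero or has drop at most $d-1$. Hence
\[
M(\A,D)\le(q^{-1}+q^{-3})\,q^{3d-(I-i-2)/4}=(q^{-1/2}+q^{-5/2})\,q^{3d-(I-i)/4}.
\]
Since $q^{-1/2}+q^{-5/2}<1$ for $q\ge2$, this proves \eqref{eq:induct} and the theorem.\qed

\section{Proof of Theorem~\ref{thm:A}}\label{sec:A}

Fix an admissible family, and let $r,\Delta,c$ be as in Lemma~\ref{lem:family}. Let $\X$ be a member over $\O_k$. By Lemma~\ref{lem:family}(\ref{u2}), the invariant \eqref{eq:delta} is at most $\Delta$ for every class of positive conductor on $\X$. By Lemma~\ref{lem:blowup} and Corollary~\ref{cor:convex}, all drops are at most $\Delta$, and the invariant \eqref{eq:delta} is also at most $\Delta$ on each model $\X_D$. So Theorem~\ref{thm:B} applies with $\delta=\Delta$ on all of these models.

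We pass from exponential sums to surjectivity by Fourier inversion.

\begin{lemma}\label{lem:Fourier}
Let $A$ be a torsion Abelian group, $\Omega$ a compact space with a Borel probability measure, and $\phi\colon\Omega\to A^\vee$ a continuous map. Suppose that
\[
\eta=\sum_{a\ne0}\Bigl|\int_\Omega\psi(\phi(x)(a))\,dx\Bigr|<1.
\]
Then the image measure has a continuous density which differs from $1$ by at most $\eta$, and $\phi$ is surjective.
\end{lemma}

\begin{proof}
The Fourier series of the image measure converges absolutely and has constant term $1$. Its sum is the required density, and is everywhere positive. So the image of $\phi$ is dense. It is also compact.
\end{proof}

Choose a positive integer $N$, depending only on $r$ and $\Delta$, such that
\begin{equation}\label{eq:N}
\sum_{n>N}(qn)^r\,q^{\,3\Delta+\frac12-\frac{n}{8\Delta}}\le\frac1{2q}\qquad\text{for all }q\ge2.
\end{equation}
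This is possible: for large $n$, each term multiplied by $q$ is a decreasing function of $q$, and the series converges for $q=2$.

\begin{lemma}\label{lem:tail}
Suppose that $ef\ge8r\Delta$. Let $\X'$ be $\X$ or one of the models $\X_D$, and let $D'$ be a residue disc of $\X'$. Take conductors with respect to $\X'$. Then
\[
\sum M(\A,D')\le\frac1{2q},
\]
where the sum is over the classes of conductor greater than $N$, modulo those of conductor zero.
\end{lemma}

\begin{proof}
The terms are well defined by Proposition~\ref{prop:facts}(\ref{f1}). By Lemma~\ref{lem:count}, the number of terms of conductor $n$ is at most
\[
(pn)^rq^{rn/(ef)}\le(qn)^rq^{n/(8\Delta)}.
\]
By Theorem~\ref{thm:B} with $s=1$, each of them is at most $q^{3\Delta+1/2-n/(4\Delta)}$. Now use \eqref{eq:N}.
\end{proof}

Each part of Theorem~\ref{thm:A} remains true when $C$ is increased, so we may treat the three parts separately. Put
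\[
p_0=\max\bigl(c,\ 16\Delta(5r+3\Delta+2)\bigr).
\]

\begin{proof}[Proof of Theorem~\ref{thm:A}(\ref{A2})]
Suppose that $p\ge p_0$ and $1\le s\le p/(4\Delta)$. We show that
\begin{equation}\label{eq:largep}
\sum_{\A}M(\A,B(P,s))\le q^{-p/(8\Delta)},
\end{equation}
where $\A$ runs over the non-zero elements of $\Br X/\fil_0\Br X$.

There are no non-zero regular $1$-forms on $Y$. By Proposition~\ref{prop:facts}(\ref{f4}), the sum is empty unless $e\ge p-1$, which we now assume. By Proposition~\ref{prop:facts}(\ref{f3}), every positive conductor has the form $jp$ with $j\ge1$. By Lemma~\ref{lem:count}, the number of terms of conductor $jp$ is at most
\[
(jp^2)^r\,p^{rjp/(p-1)}\le p^{5rj}\le q^{5rj}.
\]
By Theorem~\ref{thm:B}, their total is at most $q^{b_j}$, where
\begin{align*}
b_j&=5rj+3\Delta+\frac{s+1}4-\frac{jp}{4\Delta}\\
&\le j\Bigl(5r+3\Delta+\frac14-\frac{3p}{16\Delta}\Bigr)\le-j\Bigl(\frac{p}{8\Delta}+1\Bigr).
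\end{align*}
Summing over $j\ge1$ gives \eqref{eq:largep}.

Now take $C\ge p_0$. If $1\le s\le p/C$, then $p\ge p_0$ and $s\le p/(4\Delta)$, and also $q^{-p/(8\Delta)}\le q^{-p/C}$. Apply Lemma~\ref{lem:Fourier} to the map $Q\mapsto\ev(Q)-\ev(P)$ on $B(P,s)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:A}(\ref{A1})]
Assume that $q\ge\max(c,p_0^{8r\Delta})$. Then $X(k)$ is non-empty. By Lemma~\ref{lem:Fourier}, it suffices to find $c'$, depending only on the family, with
\[
\sum_\A M(\A,X(k))\le c'/q,
\]
where the sum is again over the non-zero elements of $\Br X/\fil_0\Br X$. We then take $C>c'$. If $p\ge p_0$, the bound follows by averaging \eqref{eq:largep} over the residue discs.

Suppose that $p<p_0$. Then $f\ge8r\Delta$. Averaging Lemma~\ref{lem:tail} over the residue discs shows that the classes of conductor greater than $N$ contribute at most $1/(2q)$. By Lemma~\ref{lem:count}, there are at most $(p_0N)^rp_0^{rN}$ other terms. For one of these, let $\omega=\beta$ if $\beta\ne0$, and let $\omega=\alpha$ otherwise. By Lemma~\ref{lem:family}, $\omega$ vanishes at a proportion at most $2c/q$ of the points of $Y(\F)$. Lemma~\ref{lem:small} applies at all the other points, so $M(\A,X(k))\le(2c+1)/q$.
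\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:A}(\ref{A3})]
Here the residue field may be small, and classes of small conductor need not oscillate. We look for a ball on which every class has either conductor zero or large conductor.

Choose a positive integer $J$ with $J>r(2+\log_2(\Delta JN))$, and put $R=\Delta JN$. Take $C\ge\max(R,8r\Delta)$ and suppose that $e\ge C$. Let $P\in X(k)$. Put $G_0=\fil_0\Br X$. For $i\ge1$, let $G_i\subset\Br X$ be the group of classes of conductor zero on $\X_{B(P,i)}$. These groups increase with $i$. Since all drops are at most $\Delta$, we have $G_i\subset\fil_{i\Delta}\Br X$. This gives a chain
\[
G_0\subset G_N\subset G_{2N}\subset\dots\subset G_{JN}\subset\fil_R\Br X.
\]
By Lemma~\ref{lem:count} and the inequality $e\ge R$, the $p$-group $\fil_R\Br X/G_0$ has order at most $(p^2R)^r$. Its length is therefore less than $J$. So $G_s=G_{s+N}$ for some $s\in\{0,N,\dots,(J-1)N\}$.

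Let $\X'=\X_{B(P,s)}$, or $\X'=\X$ if $s=0$. A class outside $G_s$ still has positive conductor $N$ levels further along $P$. Positive conductors decrease strictly, so its conductor on $\X'$ is greater than $N$. Lemmas~\ref{lem:tail} and~\ref{lem:Fourier} now show that
\[
B(P,s+1)\to(\Br X/G_s)^\vee,\qquad Q\mapsto\ev(Q)-\ev(P),
\]
is surjective. As $G_s\subset\fil_C\Br X$, the target contains $(\Br X/\fil_C\Br X)^\vee$.
\end{proof}

\section{Applications to the Brauer--Manin obstruction}\label{sec:global}

\begin{proof}[Proof of Theorem~\ref{thm:C}]
For $v\notin S$, write $V_v=V\times_LL_v$. Put $F_v=\fil_0\Br V_v$ if $q_v\ge C$, and $F_v=\fil_C\Br V_v$ otherwise. A class in $\Br V$ extends to the model at almost all places, so there is an injection
\[
\Br V/G\hookrightarrow\bigoplus_{v\notin S}\Br V_v/F_v.
\]
Let $(P_v)\in V(\Ad_L)^G$. The character $\A\mapsto\sum_v\inv_v\A(P_v)$ of $\Br V/G$ extends to a character $(\chi_v)_{v\notin S}$ of the direct sum.

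For each $v\notin S$, Theorem~\ref{thm:A} provides $Q_v\in V(L_v)$ with $\ev(Q_v)=\ev(P_v)-\chi_v$. If $p_v\ge C$ we use part~(\ref{A2}), and take $Q_v$ in $B(P_v,\lfloor p_v/C\rfloor)$. If $p_v<C$ no congruence is required, and we use part~(\ref{A1}) or part~(\ref{A3}). Put $Q_v=P_v$ for $v\in S$. Then $(Q_v)$ is orthogonal to $\Br V$, which proves~(\ref{C1}).

Under the hypothesis of~(\ref{C2}), the classes in $G$ have constant evaluation outside $S$, by Lemma~\ref{lem:tame}. So $V(\Ad_L)^G$ is a product of the stated shape. By~(\ref{C1}), it has the same projection to $\prod_{v\in S}V(L_v)$ as $V(\Ad_L)^{\Br}$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:cycles}]
By Theorem~\ref{thm:A}(\ref{A1}), each local zero-cycle of degree one at a finite place defines the same character as some local point. Complex places contribute nothing.
\end{proof}

It remains to prove Theorem~\ref{thm:D}. We construct a threefold mapping to a K3 surface, whose $p$-adic points all lie in one residue disc on which the map is nearly constant. Apart from standard Lefschetz theorems, we use three results.
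\begin{itemize}
\item An open subscheme of a projective space over $\Z$ which meets every fibre has a point over the ring of integers of some number field \cite{Rumely,MB}.
\item Let a smooth proper variety over a number field have a non-zero global $2$-form and good ordinary reduction at a place above $p$. Then, over a finite extension, some class of $p$-power order has non-constant evaluation at a place above $p$ \cite[Theorem~C]{BN}.
\item Let $U$ be a smooth subvariety and $\mathcal D$ a finite subscheme of a projective space over a finite field. In every large degree there is a form with prescribed restriction to $\mathcal D$ whose zero locus on $U\setminus\mathcal D$ is smooth of codimension one \cite[Theorem~1.2]{Poonen}. Here $\O(1)$ is trivialised on each component of $\mathcal D$ by a coordinate.
\end{itemize}

\begin{proof}[Proof of Theorem~\ref{thm:D}]
\emph{Step 1: a K3 surface.} Consider the space of smooth quartic surfaces through a fixed point $z\in\P^3(\Z)$. Remove the closed locus of non-ordinary surfaces in characteristic $p$. The rest meets every fibre, since the general quartic is ordinary \cite{Illusie}. We obtain a quartic $K$ through $z$, smooth over the integers of a number field $L_0$ and ordinary above $p$.

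After enlarging $L_0$, we may assume that it is totally imaginary, that its places above $p$ have norm at least $q_0$, and that some $\A\in\Br K$ of $p$-power order has non-constant evaluation at a place $w\mid p$. Normalise $\A$ so that $\A(z)=0$. By Proposition~\ref{prop:facts}(\ref{f1}) and Lemma~\ref{lem:tame}, $\A$ evaluates to zero at every place not above $p$, over every finite extension of $L_0$.

Choose $z_w\in K(L_{0,w})$ with $\A(z_w)\ne0$, and put $z_v=z$ for the other places $v\mid p$. Choose $a\ge2$ such that $\A$ is constant on each ball $B(z_v,a)$.

\emph{Step 2: a threefold.} Let $W=K\times\P^3$, in its Segre embedding, and let $\mathcal W$ be its smooth model. Fix $o\in\P^3(\Z)$. Choose closed points $t_2,t_3$ of degrees $2$ and $3$ on a coordinate line of $\{z\}\times\P^3$, defined by monic integral polynomials that are irreducible modulo every $v\mid p$.

For $v\mid p$, let $\mathcal D_v\subset\mathcal W_{\O_v}$ be the disjoint union of the following finite $\O_v$-schemes. On each we specify two functions $g_1,g_2$.
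\begin{itemize}
\item The subscheme defined by the $a$th power of the ideal of the section $(z_v,o)$. Here $g_1,g_2$ are pulled back from local equations for the section $z_v$ of the model of $K$.
\item The subschemes defined by the squares of the ideals of the closures of $t_2$ and $t_3$. Here $g_1,g_2$ are pulled back from local equations for the section $z$.
\item One section through each remaining rational point of the special fibre. Here $g_1=g_2=1$.
\end{itemize}
Apply Poonen's theorem twice, choosing large degrees $d_1$ and then $d_2$ that work for all $v\mid p$. We obtain forms over each residue field which restrict to $g_1,g_2$ and cut out, successively, a smooth fourfold and a smooth threefold. At points of $\mathcal D_v$ smoothness follows from the choice of the $g_i$. For large $d_i$ the restriction from forms over $\O_v$ to $\mathcal D_v$ is surjective. So our forms lift to forms $\Phi_{1,v},\Phi_{2,v}$ over $\O_v$ which restrict exactly to $g_1,g_2$. In particular, they vanish at $t_2$ and $t_3$.

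By weak approximation, there are forms $\Phi_1,\Phi_2$ over $L_0$ which vanish at $t_2,t_3$ and are congruent to $\Phi_{1,v},\Phi_{2,v}$ modulo $\p_v^a$ for all $v\mid p$. Let $V_0\subset W$ be their zero locus. It is a smooth threefold with good reduction above $p$, and it is geometrically simply connected by the Lefschetz theorem.

For $v\mid p$, the special fibre of $V_0$ has exactly one rational point, the reduction of $(z_v,o)$. Thus $V_0(L_{0,v})$ is non-empty. At any of its points, the local equations of $z_v$ take values in $\p_v^a$. Hence $V_0(L_{0,v})$ projects into $B(z_v,a)$, and the pullback of $\A$ is constant on it with value $\A(z_v)$.

\emph{Step 3: the field.} Let $\nu\in\{5,7\}$ be different from $p$. Let $\Sigma$ be the finite set of finite places $v\nmid p$ of $L_0$ such that $V_0(L_{0,v})=\emptyset$ or $p_v\le\nu[L_0:\Q]+1$. The integer $\nu$ is a sum of twos and threes. By weak approximation and Krasner's lemma, there is a field extension $L/L_0$ of degree $\nu$ such that
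\begin{itemize}
\item every place above $p$ splits completely in $L$;
\item for $v\in\Sigma$, the algebra $L\otimes L_{0,v}$ is a product of copies of $L_0(t_2)\otimes L_{0,v}$ and $L_0(t_3)\otimes L_{0,v}$.
\end{itemize}
Put $V=V_0\times_{L_0}L$. Property~(1) holds. The variety $V$ has an adelic point $(P_u)$ such that $P_u$ projects to $z$ for every $u$ above $\Sigma$. On any adelic point, the local invariants of $\A$ add up to $\nu\inv_w\A(z_w)$. This is non-zero because $p\nmid\nu$, which proves~(2).

\emph{Step 4: the other classes.} By the weak Lefschetz theorem, $\H^i(\bar W,\mu_n)\to\H^i(\bar V,\mu_n)$ is bijective for $i\le2$ and injective for $i=3$. The cone of the map on geometric cohomology therefore lies in degrees at least $3$. It follows that $\H^2(W_L,\mu_n)\to\H^2(V,\mu_n)$ is surjective for all $n$. Hence so is $\Br K_L=\Br W_L\to\Br V$.

Let $\B\in\Br V$ have conductor zero at all places above $p$. After subtracting a constant class, we may assume that $\B$ comes from a class on $K_L$ which vanishes at $z$. We check that $\B(P_u)=0$ at each finite place $u$ of $L$.
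\begin{itemize}
\item If $u$ lies above $\Sigma$, this holds because $P_u$ projects to $z$.
\item If $u$ lies above neither $\Sigma$ nor $p$, then $e_u\le[L:\Q]<p_u-1$. A smooth quartic surface has no non-zero regular $1$-form. By Proposition~\ref{prop:facts}(\ref{f4}) and Lemma~\ref{lem:tame}, every class on $K_L$ is constant on $K(L_u)$, so the value is that at $z$.
\item If $u\mid p$, then Lemma~\ref{lem:tame} shows that $\B$ takes the same value on all zero-cycles of degree one on $V_u$. The cycle $t_3-t_2$ has degree one and lies over $z$, so this value is zero.
\end{itemize}
The Archimedean places are complex. Thus $(P_u)$ is orthogonal to $\B$, which proves~(3).
\end{proof}

\end{document}
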